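\documentclass[12pt,leqno,a4paper]{amsart}
\title{Hilbert schemes of a semistable degeneration of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{times,mathptmx}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}

\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lct}{lct}

\begin{document}

\baselineskip 17pt
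\parskip 5pt

\begin{abstract}
We prove that the relative Hilbert scheme of $n$ points of a semistable degeneration of surfaces
is flat over the base, has only Gorenstein terminal singularities, and has reduced semi-log-canonical fibers.
There is no restriction on $n$, and triple points are allowed.
Flatness and reducedness hold for every family of surfaces with semi-log-canonical hypersurface singularities.
We also deduce that the Hilbert scheme of at most $14$ points on a smooth threefold is a normal Gorenstein variety.
\end{abstract}

\maketitle

\section*{Introduction}

For a smooth family of surfaces $\mathcal S\to B$, Fogarty \cite{F} proved that the relative Hilbert scheme
$\Hilb^n(\mathcal S/B)$ is smooth over $B$. Its Hilbert--Chow morphism is crepant, and this is how
a family of K3 surfaces produces a family of irreducible symplectic manifolds \cite{Be}.

Nagai \cite{N2} asked how singular $\Hilb^n(\mathcal S/B)$ becomes when $\mathcal S\to B$ is a semistable degeneration.
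For curves the answer is due to Ran \cite{R}, and flatness is known for all families of plane curves \cite{Ra}.
For surfaces, $\Hilb^n(\mathcal S/B)$ is cut out of the Hilbert scheme of a threefold,
which has non-smoothable components for large $n$ \cite{I}.
It is therefore not clear that the relative Hilbert scheme is a degeneration of its general fiber at all,
since it might have irreducible or embedded components inside the singular fiber.
In \cite{N1,N2} it is treated for $n\leqslant 3$ and without triple points.
For general $n$ it has been replaced by other spaces, namely by birational models of the symmetric product \cite{N2}
and by Hilbert schemes of expanded degenerations \cite{GHH,T,ST}.

In this article we answer the question for all $n$ and all semistable degenerations.
\emph{The relative Hilbert scheme, with its natural scheme structure, is flat over $B$ and has only Gorenstein terminal singularities.
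It is crepant over the relative symmetric product, and its fibers are reduced and semi-log-canonical}
(Theorem \ref{main}). In particular, the relative Hilbert scheme of a Kulikov degeneration of K3 surfaces
has trivial canonical bundle, and it is already a minimal model, apart from $\mathbb Q$-factoriality (Corollary \ref{kulikov}).
The flatness and the statement on the fibers hold over an arbitrary base,
as long as the surfaces have semi-log-canonical hypersurface singularities.

The theorem also has content for a single surface. For rational double points, the Hilbert scheme is irreducible
by Zheng \cite{Z}, its reduction is normal \cite{CGGS,CY}, and Craw and Yamagishi \cite{CY} proved that it is reduced
for $n\leqslant 7$. For hypersurface singularities of multiplicity three, even irreducibility is left open in \cite{GL}.
We obtain as well that the Hilbert scheme of $n\leqslant 14$ points on a smooth threefold is an irreducible normal
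Gorenstein variety with rational singularities (Corollary \ref{threefold}).
Irreducibility was proved for $n\leqslant 11$ in \cite{DJNT}, and normality and the Gorenstein property
for $n\leqslant 7$ by Hu \cite{Hu}.

Following \cite{N2}, we begin with the symmetric product, for which we estimate discrepancies (\S 1).
Together with the Hodge filtration on vanishing cycles, the estimate shows that the reduced main component
of the Hilbert scheme of an isolated singularity is normal (\S 2, Proposition \ref{normal}).
The heart of the paper is the passage from this variety to the whole scheme.
To a subscheme over an Artin ring we attach the Pl\"ucker coordinates of its module of syzygies.
Using the normality of the main components \emph{for all lengths at once}, we prove that these coordinates satisfy every
polynomial identity that holds for free modules (\S 3, Proposition \ref{span}).
An approximation argument then places the subscheme in a generically smoothable family over a reduced base
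(\S 4, Theorem \ref{reduced}). In the last section we pass to non-isolated singularities and to families
by way of the Hilbert scheme of the ambient threefold.

\section{Discrepancies of symmetric product}

\subsection{}\label{conventions}
We work over $\mathbb C$, and surfaces and their families are quasi-projective.
We say that a surface $S$ has \emph{slc hypersurface singularities} if, \'etale locally, it is a divisor on a smooth
threefold $U$ such that $(U,S)$ is log canonical. By inversion of adjunction (\cite{Ko}, Theorem 4.9), this means that $S$ is
semi-log-canonical of embedding dimension at most three. Examples are normal crossings, pinch points, rational double points,
and simple elliptic and cusp singularities of multiplicity at most three.

The complete local ring of a relative Hilbert scheme at a point $[Z]$ depends only on the completion of the family along $Z$.
It is the completed tensor product, over the base, of the corresponding rings for the connected components of $Z$.
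We use this freely to reduce local questions to subschemes supported at one point.

\subsection{}\label{setting}
Let $\pi:\mathcal S\to B$ be a flat morphism from a smooth threefold to a smooth curve such that
$(\mathcal S,\mathcal S_b)$ is log canonical for every $b\in B$.
Let $\mathcal S^\circ\subset\mathcal S$ be the open subset where $\pi$ is smooth. Its complement has dimension at most one
and lies in finitely many fibers. The fiber product $(\mathcal S/B)^n$ is a local complete intersection that is smooth in
codimension one. Therefore
\[
X^{(n)}=\Sym^n(\mathcal S/B)=(\mathcal S/B)^n/\mathfrak S_n
\]
is normal of dimension $2n+1$.

Let $t$ be a local coordinate on $B$, and let $\eta$ generate $\omega_{\mathcal S}$ near the support of a given cycle.
Write $\eta=dt\wedge\sigma$ with a relative $2$-form $\sigma$ on $\mathcal S^\circ$, and let $\sigma_i$ be its pull-back from the
$i$-th factor. The form
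\[
\Omega=dt\wedge\sigma_1\wedge\dots\wedge\sigma_n
\]
is invariant under $\mathfrak S_n$, which acts freely in codimension one. Hence $\Omega$ is a local generator of $\omega_{X^{(n)}}$.
For a prime divisor $E$ over $X^{(n)}$, we denote the log discrepancy by $a(E)=1+\ord_E\Omega$.

We put $\mathcal H^\circ=\Hilb^n(\mathcal S^\circ/B)$. By \cite{F,Be}, it is smooth over $B$, and it is a crepant resolution
of the open subset $\Sym^n(\mathcal S^\circ/B)\subset X^{(n)}$, whose complement has codimension at least two. In particular,
\begin{equation}\label{units}
\text{every unit on $\mathcal H^\circ$ is the pull-back of a unit on $X^{(n)}$.}
\end{equation}

\begin{proposition}\label{discrepancy}
Let $E$ be a prime divisor over $X^{(n)}$ that lies over the point $t=0$, and let $e=\ord_E t$.
\begin{enumerate}[\rm (i)]
\item We have $a(E)\geqslant e$.
\item Let $\Gamma\subset\mathcal S$ be a closed subset of codimension $c\leqslant 3$.
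If every cycle in the center of $E$ meets $\Gamma$, then $a(E)\geqslant c$.
\end{enumerate}
In particular, $X^{(n)}$ has only canonical singularities and $(X^{(n)},X^{(n)}_b)$ is log canonical for every $b\in B$.
\end{proposition}

\begin{proof}
Let $\kappa$ be an algebraic closure of $\mathbb C(E)$. Completing the local ring of $E$ and extending its residue field,
we get a dominant morphism $\Spec\kappa[[s]]\to X^{(n)}$, where we may assume $t=s^e$.
The corresponding cycle is a sum of Galois orbits of points
\[
P_i:\Spec\kappa[[s^{1/k_i}]]\to\mathcal S,\qquad \sum k_i=n,
\]
and each $P_i$ is dominant. Take one of them, drop the index, and put $u=s^{1/k}$. Then
\[
P^*\eta=ke\,u^{ke}\,\frac{du}{u}\wedge\sigma_P,\qquad \sigma_P\in\Omega^2_{\kappa/\mathbb C}((u)).
\]
The form $\sigma_P$ is decomposable, because $\Omega^1_{\mathcal S/B}$ has rank two.
Thus $\sigma_P=u^w\alpha\wedge\beta$, where $\alpha$ and $\beta$ belong to a basis of $\Omega^1_{\kappa/\mathbb C}[[u]]$.

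The form $\eta/t$ has logarithmic poles on a log resolution of $(\mathcal S,\mathcal S_0)$, and $P$ lifts to the resolution.
So $P^*(\eta/t)$ has a logarithmic pole along $u=0$, that is, $w\geqslant 0$.
If $P$ sends the closed point into $\Gamma$, there are \'etale coordinates $x_1,x_2,x_3$ such that
$u$ divides $P^*x_1,\dots,P^*x_c$. Then $P^*\eta$ is $u^c$ times a logarithmic form, and
\begin{equation}\label{kew}
ke+w\geqslant c.
\end{equation}

Now write $\alpha=\sum_{j=0}^{k-1}u^j\alpha_j$ with $\alpha_j\in\Omega^1_{\kappa/\mathbb C}[[s]]$.
The wedge product of the $k$ conjugates of $\alpha$ is a constant multiple of
$u^{k(k-1)/2}\alpha_0\wedge\dots\wedge\alpha_{k-1}$, and the same holds for $\beta$.
Hence the product of the conjugates of $\sigma_P$ is divisible by $s^{w+k-1}$.
As $dt=es^{e-1}ds$, we obtain
\[
a(E)\geqslant e+\sum_i(w_i+k_i-1).
\]
This proves (i). For (ii), we keep only an orbit that satisfies \eqref{kew}.
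If $k=1$, we get $a(E)\geqslant e+w\geqslant c$. If $k\geqslant 2$, we get $a(E)\geqslant 2$,
and equality forces $(e,k,w)=(1,2,0)$, hence $c\leqslant 2$.
The last assertion follows from (i), since the divisors dominating $B$ are controlled by the crepant resolution $\mathcal H^\circ$.
\end{proof}

\begin{remark}
The proof is a computation with twisted arcs in the sense of Denef and Loeser \cite{DL}.
The term $\sum(k_i-1)$ corresponds to the lower bound for the age found in \cite{N2}, \S 4.
The smoothness of $\mathcal S$ is what gives \eqref{kew}.
\end{remark}

\section{Normality of the main component}

\subsection{}\label{isolated}
In this section and the next two, we fix a polynomial $f\in\mathbb C[x_1,x_2,x_3]$ such that
the surface $S=(f=0)$ is irreducible, passes through the origin $o$, and is smooth away from $o$,
and such that $(\mathbb A^3,S)$ is log canonical. In particular, $S$ is normal.
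Let $B\subset\mathbb A^1$ be the complement of the non-zero critical values of $f$, and let $\mathcal S=f^{-1}(B)$.
This family is as in \S\ref{setting}. With $\eta=dx_1\wedge dx_2\wedge dx_3$, the form $\Omega$ is globally defined.

We define
\[
\mathcal H\subset\Hilb^n(\mathcal S/B)\qquad\text{and}\qquad H_n\subset\Hilb^n(S)
\]
to be the closures of $\mathcal H^\circ$ and of $\Hilb^n(S\setminus o)$, with their reduced structures.
Both are irreducible. Indeed, $f$ is not a composite polynomial because $S$ is integral, so its general fiber is irreducible.

\subsection{}
Let $V=\mathbb C^n$. We consider the tuples
\[
(X_1,X_2,X_3,v,\xi,t)\in\End(V)^3\times V\times V^\vee\times B
\]
such that $v$ generates $V$ under the action of the $X_i$, which need not commute.
The group $GL(V)$ acts freely on them. The quotient $\mathcal N$ is a smooth variety of dimension $2n^2+2n+1$,
and $\omega_{\mathcal N}$ is trivial because the representation has trivial determinant.
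We choose an order of the factors in each monomial of $f$ and define a function on $\mathcal N$ by
\[
h=\tr\bigl(X_1[X_2,X_3]\bigr)+\xi\bigl(f(X)v-tv\bigr).
\]
On the subvariety $\mathcal N_0=(\xi=0)$, the critical scheme of the first term is $\Hilb^n(\mathbb A^3)\times B$ \cite{BBS}.
Inside it, $\Hilb^n(\mathcal S/B)$ is the zero scheme of the section $\tau=f(X)v-tv$ of the tautological bundle of rank $n$.
Both $h$ and $dh$ vanish along $\Hilb^n(\mathcal S/B)$.

\begin{lemma}\label{morse}
Near each point of $\mathcal H^\circ$, the function $h$ is a sum of $2n^2$ squares of analytic coordinates,
and its critical locus is $\mathcal H^\circ$.
\end{lemma}

\begin{proof}
Let $b$ be the Hessian of $h|_{\mathcal N_0}$ at the point. Its kernel is the tangent space of $\Hilb^n(\mathbb A^3)\times B$.
This has dimension at least $3n+1$, since a subscheme of a smooth surface is smoothable.
On the other hand, $\Ker b\cap\Ker d\tau$ is the tangent space of $\mathcal H^\circ$ and has dimension $2n+1$.
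So $d\tau$ is surjective on $\Ker b$. A vector $(\delta,\xi)$ lies in the kernel of the Hessian of $h$ if and only if
$d\tau(\delta)=0$ and $b(\delta,\cdot)+\xi\circ d\tau=0$. Restricting the second equation to $\Ker b$, we get $\xi=0$.
Thus the kernel is the tangent space of $\mathcal H^\circ$, and the Morse--Bott lemma applies.
\end{proof}

\begin{lemma}\label{hodge}
Let $\mu:\widetilde{\mathcal H}\to\mathcal H$ be a resolution of singularities. There is an injective homomorphism
of $\mathcal O_{\mathcal H}$-modules
\[
\iota:\mu_*\omega_{\widetilde{\mathcal H}}\to\mathcal O_{\mathcal H}
\]
that is an isomorphism over $\mathcal H^\circ$.
\end{lemma}

\begin{proof}
Let $\mathcal B=\bigoplus_{i\geqslant 0}\mathcal O_{\mathcal N}\,\partial^i\delta$ be the direct image of the
$\mathcal D$-module $\mathcal O_{\mathcal N}$ under the graph embedding of $h$.
It carries the filtration $F_k\mathcal B=\bigoplus_{i\leqslant k}\mathcal O_{\mathcal N}\,\partial^i\delta$
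and the Kashiwara--Malgrange filtration $V^\bullet$. We use the following facts.
\begin{enumerate}[(a)]
\item The module $\mathcal M=\Gr_V^0\mathcal B$ with the induced filtration $F$ underlies, up to a shift of indices,
the mixed Hodge module of unipotent vanishing cycles of $h$. Its weight graded pieces are direct sums of pure Hodge modules
with strict support \cite{S1}.
\item For a pure Hodge module with strict support $Y\subset\mathcal N$, the first non-zero step of $F$
has the same index as at the generic point of $Y$. For the intersection complex of $Y$, this step is
$\mu_*\omega_{\widetilde Y}\otimes\omega_{\mathcal N}^{-1}$, where $\mu:\widetilde Y\to Y$ is a resolution \cite{S2}.
\item For $0<\gamma\leqslant 1$, we have $\partial^k\delta\in V^\gamma$ near a point if and only if the minimal exponent
of $h$ at that point is at least $k+\gamma$ (see \cite{MP}). A sum of $2m$ squares has minimal exponent $m$.
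\end{enumerate}

Put $m=n^2$. Taking the coefficient of $\partial^m\delta$, we get an isomorphism
\[
\Gr^F_m\mathcal M\cong\mathcal I/\mathcal I'
\]
for some ideals $\mathcal I'\subset\mathcal I\subset\mathcal O_{\mathcal N}$.
By Lemma \ref{morse}, near $\mathcal H^\circ$ the module $\mathcal M$ is the direct image of a rank one local system $\mathcal L$
on $\mathcal H^\circ$ with monodromy $\pm1$. By (c), we have there $\partial^k\delta\in V^{>0}$ for $k<m$ and
$\partial^m\delta\in V^0\setminus V^{>0}$. So, near $\mathcal H^\circ$, the first non-zero step is $F_m\mathcal M$, and
$\mathcal I=\mathcal O_{\mathcal N}$. This gives
$\omega_{\mathcal H^\circ}\otimes\mathcal L\cong\mathcal O_{\mathcal H^\circ}$.

As $\omega_{\mathcal H^\circ}$ is trivial, so is the line bundle associated with $\mathcal L$.
Hence $\mathcal L$ is defined by the square root of a unit. By \eqref{units}, the unit extends to $\mathcal H$.
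Therefore $\mathcal L$ extends to a local system on $\mathcal H$ whose associated line bundle is trivial.
By (a), the intersection complex of $\mathcal H$ twisted by $\mathcal L$ is a direct summand of a weight graded piece of $\mathcal M$.
By (b), $\mu_*\omega_{\widetilde{\mathcal H}}$ is then a subquotient of $\Gr^F_m\mathcal M$, and the two agree near $\mathcal H^\circ$.

In other words, $\mu_*\omega_{\widetilde{\mathcal H}}\cong\mathcal J/\mathcal J'$ for ideals
$\mathcal J'\subset\mathcal J\subset\mathcal O_{\mathcal N}$ such that $\mathcal J$ is the unit ideal near $\mathcal H^\circ$.
The ideal $\mathcal J'$ vanishes on $\mathcal H^\circ$, hence on $\mathcal H$, and restriction of functions defines $\iota$.
It is an isomorphism over $\mathcal H^\circ$, and it is injective because its source is torsion free.
\end{proof}

\begin{proposition}\label{normal}
For every $n$, the variety $H_n$ is normal, and the subschemes containing $o$ form a closed subset
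of codimension at least two in $H_n$.
\end{proposition}

\begin{proof}
Since $X^{(n)}$ is canonical, $\Omega$ is a global section of $\mu_*\omega_{\widetilde{\mathcal H}}$.
The function $\iota(\Omega)$ is a unit on $\mathcal H^\circ$, and hence on $\mathcal H$ by \eqref{units}.
So $\iota$ is an isomorphism and
\[
\mu_*\omega_{\widetilde{\mathcal H}}=\mathcal O_{\mathcal H}\cdot\Omega .
\]
The left hand side is a module over the normalization of $\mathcal O_{\mathcal H}$, so $\mathcal H$ is normal.
The equality also shows that $\Omega$ generates $\omega_{\mathcal H}$ and that $\mathcal H$ is canonical.
In particular, $\mathcal H$ is Cohen--Macaulay (\cite{KM}, Theorem 5.22), and its log discrepancies are the numbers $a(E)$.

On a canonical variety, a subvariety of codimension at most two is the center of a divisor with $a(E)\leqslant 2$.
By Proposition \ref{discrepancy} (ii) with $\Gamma=\{o\}$, the subschemes containing $o$ therefore have codimension
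at least three in $\mathcal H$. The fiber $\mathcal H_0$ is Cohen--Macaulay, and it agrees with the smooth variety
$\Hilb^n(S\setminus o)$ outside a subset of codimension at least two. Hence it is normal and equal to $H_n$.
\end{proof}

\section{Theta functions}

Proposition \ref{normal} says nothing about other components of $\Hilb^n(S)$ or about nilpotents.
To detect these, we pair an arbitrary infinitesimal family of subschemes with the main components $H_m$ for all $m$.
The pairing is a determinant, as in strange duality for sheaves and in the theory of semi-invariants of quivers \cite{SV}.

\subsection{}\label{syzygy}
Let $A=\mathbb C[x_1,x_2,x_3]/(f)$. We fix a local Artin $\mathbb C$-algebra $R$ with residue field $\mathbb C$
and a non-empty subscheme $Z\subset S\times\Spec R$ that is flat over $R$ and supported at $o$.
Let $a_0,\dots,a_r\in A_R=A\otimes R$ generate its ideal, and define $G$ by the exact sequence
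\begin{equation}\label{presentation}
0\to G\to A_R^{r+1}\xrightarrow{\;a\;}A_R\to\mathcal O_Z\to 0 .
\end{equation}
The module $G$ is flat over $R$. Its closed fiber $G_0$ is a second syzygy, hence a maximal Cohen--Macaulay $A$-module.
Away from $o$, the module $G$ is locally free of rank $r$, and \eqref{presentation} trivializes $\det G$.

We choose a surjection $A_R^N\to G$ and put $\Lambda=\bigwedge^r(\mathbb C^N)^\vee$.
The $r$-th exterior power of the surjection is a $\Lambda\otimes R$-valued function on $S\setminus o$.
Since $S$ is normal, it extends to
\[
p=(p_I)\in\Lambda\otimes A_R,\qquad I\subset\{1,\dots,N\},\quad |I|=r .
\]
We call $p$ the \emph{Pl\"ucker vector} of $G$. If $G$ were free, $p$ would be the vector $\bigwedge^r\Phi$ of maximal minors
of an $r\times N$ matrix $\Phi$.

\subsection{}
Let $Y$ be a reduced scheme and $M$ a flat family of $A$-modules of length $m$ parametrized by $Y$.
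We regard $M$ as a vector bundle of rank $m$ on $Y$, and we use the same letter for its pull-back to $Y_R=Y\times\Spec R$.
Let $Y^\circ\subset Y$ be the open subset where the support of $M$ avoids $o$.

Locally on $Y^\circ_R$, we can choose a basis of $G$ along the support of $M$ whose determinant is the given trivialization.
The surjection $A_R^N\to G$ then becomes a matrix $\Phi$ with $\bigwedge^r\Phi=p$, which induces a map $M^N\to M^r$.
We define the \emph{theta function} of $M$ to be its top exterior power
\[
\theta_M:\bigwedge\nolimits^{rm}(M^N)\to\det(G\otimes_AM)\xrightarrow{\;\sim\;}(\det M)^{\otimes r}.
\]
A change of basis $g$ acts on $M^r$ as a block matrix with commuting blocks. Its determinant is that of the
multiplication by $\det g=1$ on $M$. So $\theta_M$ is well defined on $Y^\circ_R$, and it commutes with base change.

For an exact sequence $0\to M'\to M\to M''\to 0$ of such families, of lengths $m'$, $m$ and $m''$,
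the map $M^N\to M^r$ is block triangular. Hence
\begin{equation}\label{multiplicative}
\theta_M(\beta'\wedge\beta)=\pm\,\theta_{M'}(\beta')\otimes\theta_{M''}(\beta'')
\end{equation}
for $\beta'\in\bigwedge^{rm'}(M'^N)$ and $\beta\in\bigwedge^{rm''}(M^N)$, where $\beta''$ is the image of $\beta$.

\begin{lemma}\label{cyclic}
Let $W$ be the universal subscheme over $H_m$. Then $\theta_{\mathcal O_W}$ extends to $(H_m)_R$.
The extension is surjective at every point $[W_0]$ such that $\mathcal O_{W_0}$ has finite projective dimension over $A$.
\end{lemma}

\begin{proof}
By Proposition \ref{normal}, a section of a vector bundle on an open subset of $(H_m)_R$
extends across the locus of subschemes containing $o$. This gives the first assertion.

A maximal Cohen--Macaulay module over a Gorenstein ring is a syzygy of arbitrarily high order.
So $\Tor_1^A(G_0,\mathcal O_{W_0})=0$ for $W_0$ as in the statement.
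Tensoring a free resolution of $G$ with $\mathcal O_W$, we get a complex of vector bundles on $(H_m)_R$ whose fiber at $[W_0]$
is exact in degree one. Its cokernel $G\otimes_A\mathcal O_W$ is therefore locally free near $[W_0]$.
The isomorphism of line bundles $\det(G\otimes_A\mathcal O_W)\cong(\det\mathcal O_W)^{\otimes r}$ and its inverse
both extend to a neighborhood of $[W_0]$, and the second assertion follows.
\end{proof}

\subsection{}
We need the same extension property on an affine variety, where invariant theory is available.
Let $V=\mathbb C^m$. Points $z_1,\dots,z_m$ of $S$ define a triple of diagonal matrices.
Let $C_m\subset\End(V)^3$ be the closure of the set of all conjugates of such triples, with its reduced structure.
It is an irreducible affine variety, and it carries a family $M$ of $A$-module structures on $V$.
These modules are not cyclic in general, but we can compare them with cyclic ones by a Bourbaki sequence.

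\begin{proposition}\label{affine}
The theta function $\theta_M$ extends to $(C_m)_R$.
\end{proposition}

\begin{proof}
The basis of $V$ gives a surjection $\mathcal O^m\to M$ on $S\times C_m$.
Choose finitely many generators of its kernel. Let $L$ be the affine space of $(m-1)$-tuples of linear combinations
of these generators with constant coefficients. On $S\times C_m\times L$, we have a tautological map
\[
\varphi:\mathcal O^{m-1}\to\mathcal O^m
\]
whose composition with the surjection to $M$ is zero. Outside the support of $M$, the chosen generators span $\mathcal O^m$.
This has two consequences. First, over the generic point of $C_m\times L$, the degeneracy locus of $\varphi$ avoids $o$.
Second, for a given point $M_0\in C_m$ and a general $\ell\in L$, the degeneracy locus over $(M_0,\ell)$ is finite.

Let $Y$ be the spectrum of the henselization of $C_m\times L$ at $(M_0,\ell)$. It is reduced.
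The scheme defined in $S\times Y$ by the maximal minors of $\varphi$ is the disjoint union of a scheme $W$ finite over $Y$
and a scheme that misses the closed fiber. We remove the latter from $S\times Y$, which does not affect $M$.
The Hilbert--Burch complex
\[
0\to\mathcal O^{m-1}\xrightarrow{\;\varphi\;}\mathcal O^m\to\mathcal O\to\mathcal O_W\to 0
\]
is exact on the closed fiber, because $S$ is Cohen--Macaulay. Hence it is exact near that fiber, and $W$ is flat over $Y$,
say of degree $w$. The surjection $\mathcal O^m\to M$ thus factors through the ideal of $W$.
The kernel of the induced map is the ideal of a subscheme $W'$, and we have
\[
0\to M\to\mathcal O_{W'}\to\mathcal O_W\to 0 .
\]
In particular, $W'$ is finite and flat of degree $m+w$ over $Y$.

Over the generic points of $Y$, both $W$ and $W'$ avoid $o$. So they define morphisms from $Y$ to $H_w$ and $H_{m+w}$.
By Lemma \ref{cyclic}, $\theta_{\mathcal O_{W'}}$ is regular on $Y_R$, and $\theta_{\mathcal O_W}$ is regular and surjective.
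Choosing $\beta$ in \eqref{multiplicative} so that $\theta_{\mathcal O_W}(\beta'')$ is a generator, we see that $\theta_M$
is regular on $Y_R$. As $Y$ is faithfully flat over the local ring of $C_m$ at $M_0$, it is regular at $M_0$.
\end{proof}

\begin{proposition}\label{span}
For every $m$, the element $p^{\otimes m}\in(\Lambda\otimes A)^{\otimes m}\otimes R$ is an $R$-linear combination of
elements $(\bigwedge^r\Phi)^{\otimes m}$, where $\Phi$ runs over the $r\times N$ matrices with entries in $A$.
\end{proposition}

\begin{proof}
Expand $\theta_M$ in a $\mathbb C$-basis of $R$. By Proposition \ref{affine}, each coefficient is a $GL(V)$-equivariant regular map
\[
C_m\to\bigl(\bigwedge\nolimits^{rm}(V^N)\bigr)^\vee\otimes(\det V)^{\otimes r}.
\]
A matrix $\Phi$ gives such a map as well, namely $\theta_\Phi:X\mapsto\bigwedge^{rm}\Phi(X)$.
We claim that the $\theta_\Phi$ span the space of all equivariant maps.

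Since $GL(V)$ is reductive, an equivariant map extends to $\End(V)^3$.
We regard it as an alternating multilinear function of $rm$ vectors $w_{ij}\in V^N$, where $1\leqslant i\leqslant r$ and $1\leqslant j\leqslant m$.
The first fundamental theorem says that the $SL(V)$-invariants of matrices and vectors are generated by
traces of words in the matrices and by determinants of $m$ vectors to which such words have been applied (see \cite{P,SV}).
Hence, on $C_m$, our map is a linear combination of the alternations of functions
\[
\gamma(X)\prod_{i=1}^r\det\bigl(\phi_{i1}(X)w_{i1},\dots,\phi_{im}(X)w_{im}\bigr),
\]
where $\gamma$ is an invariant function and the $\phi_{ij}\in A^N$ are row vectors.
The alternation is symmetric and multilinear in $\phi_{i1},\dots,\phi_{im}$ for each $i$.
By polarization, we may assume that these are all equal to one row $\phi_i$.
By Laplace expansion, the alternation is then a constant multiple of $\gamma\cdot\theta_\Phi$, where $\Phi$ has rows $\phi_1,\dots,\phi_r$.
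Restriction to diagonal matrices embeds the invariant functions on $C_m$ into $(A^{\otimes m})^{\mathfrak S_m}$,
which is spanned by the elements $g^{\otimes m}$. So $\gamma$ is a linear combination of the functions $\det g(X)$ with $g\in A$.
Such a factor is absorbed by replacing $\phi_1$ with $g\phi_1$. This proves the claim.

Now write $\theta_M=\sum\rho_\nu\theta_{\Phi_\nu}$ with $\rho_\nu\in R$.
We evaluate this at the diagonal triple given by $z_1,\dots,z_m\in S\setminus o$.
For subsets $I_1,\dots,I_m$ of size $r$, take the wedge product of the basis vectors of $V^N=\mathbb C^N\otimes V$
indexed by the pairs $(i,j)$ with $i\in I_j$. On this element, the identity reads
\[
\prod_{j=1}^m p_{I_j}(z_j)=\sum_\nu\rho_\nu\prod_{j=1}^m\bigl(\textstyle\bigwedge^r\Phi_\nu\bigr)_{I_j}(z_j),
\]
which is the assertion.
\end{proof}

\section{Reducedness}

\begin{theorem}\label{reduced}
Let $S$ be as in \S\ref{isolated}. Then $\Hilb^n(S)=H_n$ as schemes, for every $n$.
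\end{theorem}

Proposition \ref{span} gives information only on finite jets of $p$ at the origin.
We need two lemmas to turn it into a deformation of $Z$.
The idea of smoothing a subscheme through its module of syzygies appears in \cite{Z}.

\subsection{}
We keep the notation of \S\ref{syzygy}. Let $(\hat A,\mathfrak m)$ be the completion of $A$ at $o$.
By a \emph{parameter ring} we mean a complete noetherian local $\mathbb C$-algebra $(T,\mathfrak m_T)$ with residue field $\mathbb C$,
and we put $\hat A_T=T[[x_1,x_2,x_3]]/(f)$.
Let $Q$ be the column vector of the Pl\"ucker quadrics on $\Lambda$.
We call $q\in\Lambda\otimes\hat A_T$ a \emph{solution} if $Q(q)=0$.
We write $(q)$ for the ideal generated by the coordinates $q_I$, and $p_0$ for the reduction of $p$ modulo $\mathfrak m_R$.
Since $S$ is smooth away from $o$, we can fix $c\geqslant 1$ such that
\[
\mathfrak m^c\subset\bigl((\partial_1f)^r,(\partial_2f)^r,(\partial_3f)^r\bigr)\hat A .
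\]

Suppose that $T$ is Artin and that $q$ is a solution that reduces to $p_0$.
Then $q$ has no zero on the punctured spectrum of $\hat A_T$.
So it defines there a locally free quotient $\mathcal O^N\to\mathcal G$ of rank $r$, together with a trivialization of $\det\mathcal G$.

\begin{lemma}\label{solutions}
In this situation, $G(q)=H^0(\mathcal G)$ is a $T$-flat quotient of $\hat A_T^N$.
Its formation commutes with base change, and its closed fiber is $\hat G_0=G_0\otimes_A\hat A$.
Moreover, $\mathfrak m^c\hat A_T\subset(q)$.
\end{lemma}

\begin{proof}
The functor $F(L)=H^0(\mathcal G\otimes_TL)$ on finite $T$-modules is left exact.
Since $\hat G_0$ has depth two, we have $F(\mathbb C)=\hat G_0$, which is a quotient of $\hat A^N$.
By induction on the length, $\hat A_T^N\otimes_TL\to F(L)$ is surjective for every $L$.
Hence $F$ is exact and $F(L)=G(q)\otimes_TL$. This proves all but the last assertion.

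By flatness, $G(q)$ has a free resolution of length one over $T[[x_1,x_2,x_3]]$, as its closed fiber does.
Thus it is the cokernel of an $N\times N$ matrix $\alpha$, and there is a matrix $\beta$ with $\alpha\beta=\beta\alpha=f$.
The matrix $(\partial_i\alpha)\beta$ induces a homomorphism $G(q)\to\hat A_T^N$.
The identity $\partial_if=(\partial_i\alpha)\beta+\alpha(\partial_i\beta)$ shows that its composition with the projection to $G(q)$
is the multiplication by $\partial_if$. Taking $r$-th exterior powers on the punctured spectrum, we get
$(\partial_if)^r=\sum\lambda_Iq_I$ for some functions $\lambda_I$. These extend to elements of $\hat A_T$, which has depth two.
\end{proof}

\subsection{}
The point of the last assertion is that $c$ does not depend on $T$.
We also need a version of the approximation lemma of Elkik \cite{E1} whose constants do not depend on $T$.

Let $y_I$ be the coordinates on $\Lambda$ and $J$ the Jacobian matrix of $Q$.
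The cone $(Q=0)$ is smooth where $y_I\neq0$, so its conormal sequence splits there.
Clearing denominators, we find an integer $d\geqslant1$ and matrices of polynomials $L_I$ such that
\begin{equation}\label{splitting}
y_I^d\,Q\equiv JL_IQ\mod (Q)^2
\end{equation}
for every $I$.

\begin{lemma}\label{newton}
Let $u,v$ be a system of parameters of $\hat A$, let $T$ be a parameter ring, and let $\mathfrak k\subset T$ be a proper ideal.
Suppose that $q\in\Lambda\otimes\hat A_T$ satisfies the following conditions:
\begin{enumerate}[\rm (i)]
\item $u$ and $v$ belong to the ideal generated by the $q_I^d$.
\item $Q(q)$ vanishes modulo $(u^3,v^3)$, and also modulo $\mathfrak k$.
\end{enumerate}
Then there is a solution that is congruent to $q$ modulo $(u^2,v^2)$, and also modulo $\mathfrak k$.
\end{lemma}

\begin{proof}
Let $(P,z)$ be either $(\hat A_T/(v^3),u)$ or $(\hat A_T,v)$.
Then $z$ is a non-zero divisor on both $P$ and $P/\mathfrak kP$, so that $z^bP\cap\mathfrak kP=z^b\mathfrak kP$ for all $b$.
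Suppose that $q\in\Lambda\otimes P$ satisfies $z=\sum\lambda_Iq_I^d$, and that the entries of $\varepsilon=Q(q)$
lie in $z^b\mathfrak kP$ for some $b\geqslant3$. We put
\[
\delta=-\frac1z\sum_I\lambda_IL_I(q)\,\varepsilon\;\in\;\Lambda\otimes z^{b-1}\mathfrak kP .
\]
By \eqref{splitting}, we have $J(q)\delta\equiv-\varepsilon$ modulo $z^{2b-1}$.
Hence the entries of $Q(q+\delta)$ lie in $z^{2b-2}\mathfrak kP$, and $2b-2>b$.
As $z^2$ divides $\delta$, Nakayama's lemma shows that $z$ still belongs to the ideal generated by the $(q_I+\delta_I)^d$.
So we can iterate, and the process converges to a solution congruent to $q$ modulo $z^2\mathfrak kP$.

We first apply this to $(\hat A_T/(v^3),u)$ and lift the correction to $\Lambda\otimes u^2\mathfrak k\hat A_T$.
After this correction, the entries of $Q(q)$ lie in $v^3\mathfrak k\hat A_T$, and (i) still holds by Nakayama's lemma.
Then we apply it to $(\hat A_T,v)$.
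\end{proof}

\subsection{}\label{exact solution}
Now we show that \emph{there are a reduced parameter ring $T$, a surjection $T\to R$, and a solution $q$ over $T$ that maps to $p$,
such that each $q_I(o)\in T$ is a non-zero divisor.}

Choose a system of parameters $u,v$ of $\hat A$ in $\mathfrak m^{2cd\dim\Lambda}$.
With this choice, condition (i) of Lemma \ref{newton} holds for every $q$ such that $(q)$ contains $\mathfrak m^{2c}$.
Choose $D$ with $\mathfrak m^D\subset(u^3,v^3)$. Let
\[
Y_D\subset\Lambda\otimes\hat A/\mathfrak m^D
\]
be the closure of the set of all $\bigwedge^r\Phi$ modulo $\mathfrak m^D$. It is an irreducible reduced cone
in a finite dimensional vector space. A homogeneous polynomial of degree $m$ on this space is a linear form on its $m$-th tensor power.
By Proposition \ref{span}, such a polynomial vanishes at $p$ if it vanishes on $Y_D$.
Therefore $p$ modulo $\mathfrak m^D$ is an $R$-valued point of $Y_D$.

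The completion of $Y_D$ at the image of $p_0$ is reduced. By adjoining formal variables to it, we obtain a reduced parameter ring $T$
with a surjection $T\to R$ that extends this $R$-valued point. Let $\mathfrak k$ be the kernel.
Lift the tautological element of $\Lambda\otimes\hat A_T/\mathfrak m^D\hat A_T$ to an element $\tilde q\in\Lambda\otimes\hat A_T$ that maps to $p$.
Then $Q(\tilde q)$ vanishes modulo $\mathfrak m^D$ and modulo $\mathfrak k$.
Each $\tilde q_I(o)$ comes from a non-zero function on $Y_D$, so it is a non-zero divisor of $T$.

We claim that
\[
\mathfrak m^c\hat A_T\subset(\tilde q)+\mathfrak m_T^j\hat A_T\qquad\text{for all }j\geqslant1 .
\]
The case $j=1$ is Lemma \ref{solutions} for $p_0$. Assume the claim for $j$, and work over $T/\mathfrak m_T^{j+1}$.
Squaring the inclusion, we see that $(\tilde q)$ contains $\mathfrak m^{2c}$ there.
Lemma \ref{newton}, applied with the maximal ideal in place of $\mathfrak k$, gives a solution $q'$ that reduces to $p_0$
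and is congruent to $\tilde q$ modulo $\mathfrak m^{c+1}$.
By Lemma \ref{solutions}, we have $\mathfrak m^c\subset(q')\subset(\tilde q)+\mathfrak m^{c+1}$.
The claim for $j+1$ follows by Nakayama's lemma.

By Krull's intersection theorem, $(\tilde q)$ contains $\mathfrak m^c$ over $T$ itself.
So Lemma \ref{newton} applies to $T$, $\mathfrak k$ and $\tilde q$.
It gives a solution $q$ that maps to $p$ and satisfies $q(o)=\tilde q(o)$, as required.

\begin{proof}[Proof of Theorem \ref{reduced}]
It is enough to show that, for every $Z$ as in \S\ref{syzygy}, the morphism $\Spec R\to\Hilb^n(S)$ factors through $H_n$.
Indeed, the two schemes then have the same complete local rings at the subschemes supported at $o$,
and the general case follows from \S\ref{conventions} and Fogarty's theorem.

Take $T$ and $q$ as in \S\ref{exact solution}. Over the Artin quotients of $T$, Lemma \ref{solutions} gives compatible flat modules $G(q)$,
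and over $R$ we recover the completion of $G$. Since $\Ext^1_{\hat A}(\hat G_0,\hat A)=0$, the inclusion $G\to A_R^{r+1}$
lifts successively to all these modules. The limit is represented by an $(r+1)\times N$ matrix $\Psi$ over $\hat A_T$.

We now make this lift general. Fix $I=\{i_1<\dots<i_r\}$, and let $\Phi_I$ be the $r\times N$ matrix whose $(k,j)$-entry is
the value of $q$ on $e_{i_1}\wedge\dots\wedge e_{i_r}$ with $e_{i_k}$ replaced by $e_j$.
The rows of $\Phi_I$ define linear forms on the modules $G(q)$, and its columns indexed by $I$ form $q_I$ times the identity matrix.
Let $T'=T[[y]]$, mapped to $R$ by $y\mapsto0$, and let $\Psi'$ be obtained by adding $y\Phi_I$ to the first $r$ rows of $\Psi$.

Over an Artin quotient of $T'$, consider the $r$-th exterior power of $\Psi':\mathcal G\to\mathcal O^{r+1}$.
As $\det\mathcal G$ is trivialized, it is a linear form on $\mathcal O^{r+1}$, and it extends over the puncture.
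In the limit, we get a row vector $a'\in\hat A_{T'}^{r+1}$ that lifts $a$ and satisfies $a'\Psi'=0$.
By construction, the $r\times r$ minors of $\Psi'$ are, up to sign, the products of an entry of $a'$ and a coordinate of $q$.
Over each Artin quotient $T''$ of $T'$, the complex
\[
G(q)\xrightarrow{\;\Psi'\;}\hat A_{T''}^{r+1}\xrightarrow{\;a'\;}\hat A_{T''}
\]
consists of flat modules and is exact on the closed fiber by \eqref{presentation}. So its cokernel is flat.
Therefore $a'$ defines a subscheme $Z'\subset S\times\Spec T'$ that is finite and flat over $T'$ and restricts to $Z$.

The minor of $\Psi'(o)$ formed by the first $r$ rows and the columns $I$ is a polynomial in $y$ with leading coefficient $q_I(o)^r$.
It is non-zero at every generic point of $\Spec T'$. Hence so is $a'(o)$, which means that $Z'$ avoids $o$ over these points.
As $T'$ is reduced, the morphism $\Spec T'\to\Hilb^n(S)$ factors through $H_n$, and so does its restriction to $\Spec R$.
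\end{proof}

\section{Minimal model}

We now allow arbitrary slc hypersurface singularities, and in particular double curves and triple points.

\begin{theorem}\label{main}
Let $\pi:\mathcal S\to B$ be a flat quasi-projective morphism of schemes of finite type over $\mathbb C$
whose fibers are surfaces with slc hypersurface singularities. For every $n\geqslant1$, the following hold:
\begin{enumerate}[\rm (i)]
\item $\Hilb^n(\mathcal S/B)$ is flat over $B$.
\item Each fiber $\Hilb^n(\mathcal S_b)$ is reduced, Gorenstein and semi-log-canonical of pure dimension $2n$,
and the sets of $n$ distinct smooth points of $\mathcal S_b$ are dense in it. It is normal if $\mathcal S_b$ is normal.
\item Assume that $B$ is a smooth curve and $\mathcal S$ is smooth, as is the case for a semistable degeneration.
Then $\Hilb^n(\mathcal S/B)$ is normal and has only Gorenstein terminal singularities.
The Hilbert--Chow morphism to $\Sym^n(\mathcal S/B)$ is crepant, and the pair
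$(\Hilb^n(\mathcal S/B),\Hilb^n(\mathcal S_b))$ is log canonical for every $b\in B$.
\end{enumerate}
\end{theorem}

A finite subscheme of such a surface also lies on a surface with an isolated log canonical singularity.
The two Hilbert schemes are not isomorphic near the subscheme, but they are cut out of the same Hilbert scheme of a threefold.
The following lemma makes use of this. We write $\lct$ for the log canonical threshold.

\begin{lemma}\label{ambient}
Let $\mathfrak a\subset\mathbb C[x_1,x_2,x_3]$ be an ideal whose zero set is the origin and such that $\lct(\mathfrak a)\geqslant1$.
The subschemes of length $n\geqslant 1$ of $V(\mathfrak a)$ form a set of dimension at most $2n-2$.
At each of them, $\Hilb^n(\mathbb A^3)$ is Gorenstein of dimension $3n$.
\end{lemma}

\begin{proof}
Let $f$ be a general member of a sufficiently large finite dimensional subspace of $\mathfrak a$.
Bertini's theorem, applied on a log resolution of $\mathfrak a$, shows that $S=(f=0)$ is as in \S\ref{isolated}.
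Since $V(\mathfrak a)\subset S$, the first assertion follows from Theorem \ref{reduced} and Proposition \ref{normal}.

Let $O$ be the local ring of $\Hilb^n(\mathbb A^3)$ at a subscheme of $V(\mathfrak a)$.
The section $f$ of the tautological bundle has $n$ components. They generate an ideal $\mathfrak b\subset O$ such that
$O/\mathfrak b$ is the local ring of $\Hilb^n(S)=H_n$. This is a domain of dimension $2n$.
It is Gorenstein, because $H_n$ is a Cartier divisor on the Gorenstein variety $\mathcal H$ by the proof of Proposition \ref{normal}.
At the generic point of $H_n$, the scheme $\Hilb^n(\mathbb A^3)$ is smooth of dimension $3n$,
so the $n$ generators form a regular sequence there. Hence the surjection
\[
(O/\mathfrak b)[Y_1,\dots,Y_n]\to\bigoplus_{j\geqslant0}\mathfrak b^j/\mathfrak b^{j+1}
\]
is generically injective. Its source is torsion free, so it is an isomorphism.
This means that the generators form a regular sequence in $O$, and the second assertion follows.
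\end{proof}

\subsection{}\label{flatness}
We begin the proof of Theorem \ref{main} with a dimension count.
Let $z$ be a point of a fiber $\mathcal S_b$, and let $g\in\mathbb C[[x_1,x_2,x_3]]$ be a local equation of $\mathcal S_b$ at $z$.
Every subscheme of $\mathcal S_b$ of length $k$ supported at $z$ is contained in $V(\mathfrak a)$, where
\[
\mathfrak a=(g)+(x_1,x_2,x_3)^k,\qquad \lct(\mathfrak a)\geqslant\lct(g)=1 .
\]
By Lemma \ref{ambient}, these subschemes depend on at most $2k-2$ parameters.
If we let $z$ move, we get at most $2k$ parameters in general, and at most $2k-1$ if $z$ stays in the singular locus.
Hence $\dim\Hilb^n(\mathcal S_b)\leqslant2n$, and the subschemes that meet the singular locus form a set of dimension
at most $2n-1$. If $\mathcal S_b$ is normal, the latter bound improves to $2n-2$.

Let $Z\subset\mathcal S_b$ be a subscheme of length $n$ supported at $z$.
The completion of $\mathcal S$ at $z$ is a hypersurface in that of $\mathbb A^3\times B$.
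So the completion of $\Hilb^n(\mathcal S/B)$ at $[Z]$ is defined by $n$ equations in that of $\Hilb^n(\mathbb A^3)\times B$.
By Lemma \ref{ambient} and the dimension count, these equations restrict to a regular sequence on the fiber over $b$.
Therefore $\Hilb^n(\mathcal S/B)$ is flat over $B$ at $[Z]$, and its fiber is Gorenstein of dimension $2n$ there.
By \S\ref{conventions}, the same holds for every $Z$. This proves (i).

The dimension count now shows that the Hilbert scheme of the smooth locus of $\mathcal S_b$ is dense in $\Hilb^n(\mathcal S_b)$.
Being Cohen--Macaulay and generically smooth, $\Hilb^n(\mathcal S_b)$ is reduced.
If $\mathcal S_b$ is normal, it is smooth in codimension one, hence normal.
This proves (ii), except for semi-log-canonicity.

\subsection{}
Next, let $\mathcal S\to B$ be as in (iii), so that we are in the situation of \S\ref{setting}.
By \S\ref{flatness}, $\Hilb^n(\mathcal S/B)$ is Gorenstein of dimension $2n+1$, and the complement of its smooth open subset
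$\mathcal H^\circ$ has dimension at most $2n-1$. Hence it is normal, and its canonical sheaf is locally generated by $\Omega$.
So the Hilbert--Chow morphism is crepant, and the log canonicity in (iii) follows from Proposition \ref{discrepancy}.

Let $E$ be an exceptional divisor over $\Hilb^n(\mathcal S/B)$. If its center meets $\mathcal H^\circ$, then $a(E)\geqslant2$ by smoothness.
Otherwise, Proposition \ref{discrepancy} (ii) applies to $\Gamma=\mathcal S\setminus\mathcal S^\circ$,
and again $a(E)\geqslant2$. Thus the singularities are terminal, and (iii) is proved.

Finally, a surface with slc hypersurface singularities is, \'etale locally around any finite set, a fiber of a family as in (iii),
namely the family given by its local equations. By adjunction, its Hilbert scheme is semi-log-canonical.
This completes the proof of Theorem \ref{main}.

\begin{corollary}\label{kulikov}
Let $\mathcal S\to B$ be a projective semistable degeneration of surfaces over a smooth curve with $\omega_{\mathcal S/B}\cong\mathcal O_{\mathcal S}$,
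for example a Kulikov degeneration of K3 surfaces of type II or III.
Then $\Hilb^n(\mathcal S/B)\to B$ is a flat projective family with Gorenstein terminal total space,
trivial relative canonical bundle, and reduced semi-log-canonical fibers.
If $\mathcal S_b$ has $k$ irreducible components, then $\Hilb^n(\mathcal S_b)$ has $\binom{n+k-1}{n}$ irreducible components.
\end{corollary}

\begin{proof}
A generator $\sigma$ of $\omega_{\mathcal S/B}$ gives the generator $\sigma_1\wedge\dots\wedge\sigma_n$ of the relative canonical sheaf.
By Theorem \ref{main} (ii), the components of a fiber correspond to the distributions of $n$ points among the components of $\mathcal S_b$.
\end{proof}

\begin{remark}
Two projective terminal crepant models of $\Sym^n(\mathcal S/B)$ are isomorphic in codimension one.
For the family $x_1x_2=t$, the minimal model $Y^{(n)}$ of \cite{N2} is therefore isomorphic to $\Hilb^n(\mathcal S/B)$ in codimension one.
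By \cite{Ka}, it is connected by flops to any small projective $\mathbb Q$-factorialization of $\Hilb^n(\mathcal S/B)$.
For $n=2$, the flop is described explicitly at the end of \cite{N2}.
The pair in Theorem \ref{main} (iii) is not dlt in general, since the singular fiber has a non-normal component already in that example.
\end{remark}

\begin{corollary}\label{threefold}
Let $U$ be a smooth connected threefold and $Z\subset U$ a subscheme of length $n$ whose ideal has log canonical threshold at least one.
Then $Z$ is smoothable, and $\Hilb^n(U)$ is normal and Gorenstein with rational singularities at $[Z]$.
If $n\leqslant14$, this applies to every $Z$, so that $\Hilb^n(U)$ is an irreducible normal Gorenstein variety with rational singularities.
\end{corollary}

\begin{proof}
We may assume that $U=\mathbb A^3$ and that $Z$ is supported at the origin.
Take $f$ as in the proof of Lemma \ref{ambient} for the ideal of $Z$, and let $\mathcal S\to B$ be the family of \S\ref{isolated}.
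Then $Z$ is smoothable in $S$. Near $[Z]$, the scheme $\Hilb^n(\mathcal S/B)$ is defined by a regular sequence in $\Hilb^n(\mathbb A^3)\times B$,
and it has rational singularities by Theorem \ref{main} (iii).
A scheme has rational singularities along a Cartier divisor that has rational singularities \cite{E2}.
This proves the first assertion.

It remains to show that an ideal supported at the origin with $\lct<1$ has colength at least $15$.
Passing to an initial ideal preserves the colength and does not increase the threshold (see \cite{dFEM}).
So we may assume that the ideal is monomial. By Howald's formula \cite{Ho}, the point $(1,1,1)$ lies outside its Newton polyhedron.
Hence there are weights $0\leqslant w_1\leqslant w_2\leqslant w_3$ for the variables, which we now call $x,y,z$,
such that no monomial of weight at most $w_1+w_2+w_3$ belongs to the ideal. This excludes the fourteen monomials
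\[
1,\ x,\ y,\ z,\ x^2,\ xy,\ y^2,\ xz,\ yz,\ x^3,\ x^2y,\ xy^2,\ x^2z,\ xyz .
\]
It also excludes $z^2$ if $w_3\leqslant w_1+w_2$, and $x^4$ otherwise.
\end{proof}

\subsection{}
Neither of the two assumptions on the singularities in Theorem \ref{main} can be dropped.
Note that if a family of surfaces over a curve has smooth general fiber and flat relative Hilbert scheme,
then every subscheme of length $n$ of every fiber is smoothable.

By \cite{I}, there are non-smoothable finite subschemes of $\mathbb A^3$.
Each of them lies on a surface $(f=0)$ with isolated singularities,
and the relative Hilbert scheme of $f:\mathbb A^3\to\mathbb A^1$ is then not flat.
So the theorem fails for general hypersurface singularities.

By \cite{IE}, seven general quadratic forms in four variables define a non-smoothable subscheme of length $8$.
Two general members of their span define a cone over an elliptic quartic curve, which is a smoothable log canonical complete intersection.
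For any smoothing of this cone, the relative Hilbert scheme of $8$ points is not flat.
So the theorem also fails for log canonical singularities of embedding dimension four.

\end{document}
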